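\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Two Weight Hilbert Transform]{Two Weight Inequality for the Hilbert Transform:\\ A Proof by the Minimum Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ and $w$ be locally finite positive Borel measures on $\mathbb R$ with no point mass in common. A theorem of Lacey--Sawyer--Shen--Uriarte-Tuero and Lacey says that the Hilbert transform $H(\sigma\,\cdot)$ is bounded from $L^2(\sigma)$ to $L^2(w)$ exactly when a Poisson $A_2$ condition and two interval testing conditions hold. We give a short, self-contained proof of the whole theorem. It has two parts. An elementary reduction replaces testing on intervals by testing on the functions $1/(t-z)$. The norm inequality then follows from one Laplacian identity and the minimum principle in the upper half plane. No random grids, stopping times or energy inequalities are used.
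\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{weight} is a non-zero, locally finite, positive Borel measure on $\mathbb R$. The truncated Hilbert transforms of a measure $\nu$ are
\[
H_{\epsilon,\delta}\nu(x):=\int_{\epsilon<|y-x|<\delta}\frac{d\nu(y)}{y-x},\qquad 0<\epsilon<\delta .
\]
For two weights $\sigma$ and $w$, write $\|\cdot\|_\sigma$ and $\|\cdot\|_w$ for the $L^2$ norms, and let $\mathscr N$ be the least constant for which
\begin{equation}\label{e:norm}
\sup_{0<\epsilon<\delta}\|H_{\epsilon,\delta}(f\sigma)\|_{w}\le \mathscr N\|f\|_\sigma,\qquad f\in L^2(\sigma).
\end{equation}
Nazarov, Treil and Volberg conjectured a characterization of this inequality, see \cite{V}. It involves the Poisson averages
\[
P(\sigma,I):=\int_{\mathbb R}\frac{|I|}{|I|^2+\operatorname{dist}(x,I)^2}\,d\sigma(x).
\]
The conjecture was proved in the two papers \cite{LSSU} and \cite{L}, and our purpose is to give a simpler proof.

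\begin{theorem}\label{t:main}
Suppose that the weights $\sigma$ and $w$ have no common point mass. Then \eqref{e:norm} holds with $\mathscr N<\infty$ if and only if there are finite constants $\mathscr A_2$ and $\mathscr T$ such that, for all bounded intervals $I$ and all $0<\epsilon<\delta$,
\begin{gather}
P(\sigma,I)P(w,I)\le\mathscr A_2, \label{e:A2}\\
\int_I|H_{\epsilon,\delta}(\one_I\sigma)|^2\,dw\le\mathscr T^2\sigma(I),\qquad
\int_I|H_{\epsilon,\delta}(\one_Iw)|^2\,d\sigma\le\mathscr T^2w(I). \label{e:testing}
\end{gather}
The best constants satisfy $\mathscr N\approx\mathscr A_2^{1/2}+\mathscr T=:\mathscr H$.
\end{theorem}

The constants implied by $\lesssim$ and $\approx$ are absolute. The substance of the theorem is the bound $\mathscr N\lesssim\mathscr H$. We deduce it from a testing theorem for the Cauchy kernels
\[
k_z(t):=\frac1{t-z},\qquad z\in\mathbb C_+:=\{z:\im z>0\}.
\]
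Call $(\sigma,w)$ a \emph{discrete pair} if the two weights have finite and disjoint supports. For such a pair no truncation is needed, and we write $H\nu(x):=\int(y-x)^{-1}d\nu(y)$ for $x$ outside the support of $\nu$.

\begin{theorem}\label{t:kernel}
Let $(\sigma,w)$ be a discrete pair, and let $\mathscr K>0$ satisfy
\begin{equation}\label{e:kernel}
\|H(k_z\sigma)\|_w\le\mathscr K\|k_z\|_\sigma,\qquad
\|H(k_zw)\|_\sigma\le\mathscr K\|k_z\|_w,\qquad z\in\mathbb C_+ .
\end{equation}
Then $\|H(f\sigma)\|_w\le5\mathscr K\|f\|_\sigma$ for all $f$.
\end{theorem}

The earlier proofs of Theorem~\ref{t:main} expand $f$ and $g$ in weighted Haar bases. They build on the random grids and coronas of \cite{NTV04} and the energy inequality of \cite{LSU}. The global part of the form is controlled in \cite{LSSU} by a functional energy inequality, which rests on Sawyer's theorem for Poisson integrals \cite{S88}. The local part is controlled in \cite{L} by a recursive analysis of the stopping form. Lacey's survey \cite{Lp} assembles the full argument, and Sawyer \cite{S23} has reworked it. Hyt\"onen \cite{H} extended the characterization, with a modified $A_2$ condition, to weights with common point masses. We do not treat that extension.

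The present argument uses none of these results, and has three main features. First, the averages of $f$ over dyadic intervals are replaced by the Poisson extension of $f\sigma$ divided by that of $\sigma$. These averages already see the tails of $f$, which need no separate treatment. Second, the bilinear form is localized at each point of $\mathbb C_+$, and we subtract the value obtained by replacing $f$ and $g$ with their averages. The Laplacian of the difference has just four terms, see Lemma~\ref{l:laplace}. Third, \eqref{e:kernel} supplies an explicit superharmonic function that controls all four. Apart from calculus and basic measure theory, the only outside fact we need is the minimum principle.

\bigskip

Testing conditions entered the subject through Sawyer's work on positive operators \cite{S82,S88} and the $T1$ theorem of David and Journ\'e \cite{DJ}. Harmonic extensions also have a long history here. Nazarov and Treil \cite{NT} proved the one weight theorem by Green's formula, and \cite[\S8]{NTV99} obtains sufficient two weight conditions through Green potentials.

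The work closest to ours in method is Treil's proof \cite{T} of the reproducing kernel thesis for Hankel operators, which follows Petermichl, Treil and Wick \cite{PTW}. There, as here, kernel testing bounds a variance, and Uchiyama's lemma \cite[Appendix 3]{N} turns that bound into a Carleson embedding. Our majorant is a weighted form of this device, built from the Bellman function for the Carleson embedding theorem, see \cite{NTV99}. To our knowledge, the new ingredients are the identity of Lemma~\ref{l:laplace} and its use to prove Theorem~\ref{t:kernel}.

The two weight problem is closely tied to embeddings of model spaces, for which Nazarov and Volberg \cite{NV} showed that the reproducing kernel thesis fails. That thesis tests in one direction only, while \eqref{e:kernel} tests in both. Our proof depends on the algebra of the Cauchy kernel. The real variable method, by contrast, extends to other operators, as in the recent paper \cite{LSSW}.

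\section{Truncations and Discrete Weights}\label{s:discrete}

\subsection{The Poisson Integral}
For a real measure $\nu$ and $z\in\mathbb C_+$, put
\[
\PP\nu(z):=\int\frac{\im z}{|t-z|^2}\,d\nu(t),\qquad
\mathscr A:=\sup_{z\in\mathbb C_+}\PP\sigma(z)\,\PP w(z).
\]
If $I$ has center $\re z$ and length $\im z$, then $\PP\sigma(z)\le P(\sigma,I)\le2\PP\sigma(z)$. Hence $\mathscr A\le\mathscr A_2\le4\mathscr A$, and we work with $\mathscr A$ from now on.

We first dispose of necessity. The argument is a form of the one in \cite[\S3]{NTV04}.

\begin{proposition}\label{p:nec}
If $\sigma$ and $w$ have no common point mass, then $\mathscr T\le\mathscr N$ and $\mathscr A\le\mathscr N^2$.
\end{proposition}

\begin{proof}
The adjoint of $H_{\epsilon,\delta}(\sigma\,\cdot)$ is $-H_{\epsilon,\delta}(w\,\cdot)$, so $\mathscr T\le\mathscr N$. The kernel is real, so \eqref{e:norm} holds for complex functions once it holds for real ones. Let $J$ be a bounded interval and $h=\one_Jk_z$. Since
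\[
\im\bigl(k_z(y)\overline{k_z(x)}\bigr)=(x-y)\,\im z\;|k_z(y)|^2|k_z(x)|^2,
\]
we have
\begin{align*}
\im z\iint_{\epsilon<|y-x|<\delta}|h(y)|^2|h(x)|^2\,d\sigma(y)\,dw(x)
&=-\im\langle H_{\epsilon,\delta}(h\sigma),h\rangle_w\\
&\le\mathscr N\|h\|_\sigma\|h\|_w .
\end{align*}
The diagonal has $\sigma\times w$ measure zero. Letting $\epsilon\to0$ and $\delta\to\infty$ therefore gives $\im z\,\|h\|_\sigma\|h\|_w\le\mathscr N$. Square this and let $J$ increase to $\mathbb R$.
\end{proof}

\subsection{Choice of Truncation}
As in \cite[\S2.1]{LSSU}, the $A_2$ condition lets us alter the kernel at the scale of the truncation. Put $J_n:=[n,n+1)$ for $n\in\mathbb Z$.

\begin{lemma}\label{l:error}
A kernel $L$ with $|L(x,y)|\le(1+(x-y)^2)^{-1}$ defines an operator from $L^2(\sigma)$ to $L^2(w)$ of norm $\lesssim\mathscr A^{1/2}$.
\end{lemma}

\begin{proof}
For $x\in J_n$ we have $w(J_n)\le2\PP w(x+i)$, so $\PP\sigma(x+i)\,w(J_n)\le2\mathscr A$. It follows that $\int_{J_n}\PP\sigma(x+i)\,dw(x)\le2\mathscr A$. By Cauchy--Schwarz in $y$,
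\[
\int\Bigl(\int\frac{|f(y)|\,d\sigma(y)}{1+(x-y)^2}\Bigr)^2dw(x)
\le\int|f(y)|^2\sum_n\int_{J_n}\frac{\PP\sigma(x+i)\,dw(x)}{1+(x-y)^2}\,d\sigma(y).
\]
The sum is $\lesssim\mathscr A\sum_n(1+(n-y)^2)^{-1}\lesssim\mathscr A$.
\end{proof}

\subsection{Discrete Pairs}
For a discrete pair, let $\mathscr N_0$ and $\mathscr T_0$ be the best constants in \eqref{e:norm} and \eqref{e:testing} with $H$ in place of $H_{\epsilon,\delta}$.

\begin{lemma}\label{l:discrete}
Suppose that $\mathscr N_0\lesssim\mathscr A^{1/2}+\mathscr T_0$ for every discrete pair. Then $\mathscr N\lesssim\mathscr H$ for every pair of weights.
\end{lemma}

\begin{proof}
Restricting both weights to one bounded interval increases neither $\mathscr A$ nor $\mathscr T$. By Fatou's lemma we may thus assume that they have compact support. Let $H_\epsilon$ and $H'_\epsilon$ be the Hilbert transforms truncated to $|y-x|>\epsilon$ and to $|y-x|\ge\epsilon$, respectively. Then $H_{\epsilon,\delta}=H_\epsilon-H'_\delta$, and taking $\delta$ large shows that $H_\epsilon$ satisfies \eqref{e:testing}. A dilation of the line multiplies the operator norms, $\mathscr T$ and $\mathscr A^{1/2}$ by the same factor. So it suffices to bound $H_1$ and $H_1'$.

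Put $\pi(y):=\lfloor y\rfloor$ and $\pi'(x):=\lfloor x\rfloor+\frac12$. The images of $\sigma$ and $w$ under these maps form a discrete pair,
\[
\tilde\sigma:=\sum_n\sigma(J_n)\delta_n,\qquad \tilde w:=\sum_nw(J_n)\delta_{n+1/2}.
\]
We mark its constants with a tilde. Let $\tilde H$ be the operator with kernel $1/(\pi(y)-\pi'(x))$. The denominator has modulus at least $\frac12$, and differs from $y-x$ by at most $\frac32$. Hence the kernel differs from those of $H_1$ and $H_1'$ by $O\bigl((1+(x-y)^2)^{-1}\bigr)$. By Lemma~\ref{l:error},
\begin{equation}\label{e:close}
\|\tilde H-H_1\|+\|\tilde H-H_1'\|\lesssim\mathscr A^{1/2},
\end{equation}
the norms being taken from $L^2(\sigma)$ to $L^2(w)$.

If $\tilde f(n)$ is the $\sigma$-average of $f$ on $J_n$, then $\tilde H(f\sigma)=H(\tilde f\tilde\sigma)\circ\pi'$ and $\|\tilde f\|_{\tilde\sigma}\le\|f\|_\sigma$. Thus $\|\tilde H\|\le\tilde{\mathscr N}_0$. It remains to show that $\tilde{\mathscr A}\lesssim\mathscr A$ and $\tilde{\mathscr T}_0\lesssim\mathscr H$.

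\smallskip
\emph{The $A_2$ condition.} Let $z=\xi+i\eta$. If $\eta\ge1$, moving $t$ by at most one changes $|t-z|$ by a factor of at most two, so $\PP\tilde\sigma(z)\PP\tilde w(z)\le16\mathscr A$. Let $\eta<1$. The point $\xi$ is at distance at least $\frac14$ from one of the two supports, say that of $\tilde w$. Comparing Poisson kernels gives
\[
\PP\tilde w(z)\le17\eta\,\PP\tilde w(\xi+i),\qquad
\PP\tilde\sigma(z)\le\eta^{-1}\PP\tilde\sigma(\xi+i).
\]
The product is $\lesssim\mathscr A$ by the first case.

\smallskip
\emph{The testing conditions.} Let $I$ be a bounded interval with $\tilde\sigma(I)>0$. The interval $J:=\pi^{-1}(I)$ is a union of intervals $J_n$, and $\sigma(J)=\tilde\sigma(I)$. By \eqref{e:close} and the testing condition for $H_1$,
\[
\int_J|H(\one_I\tilde\sigma)|^2\,d\tilde w=\int_J|\tilde H(\one_J\sigma)|^2\,dw\lesssim\mathscr H^2\tilde\sigma(I).
\]
The set $I\setminus J$ contains at most one atom $x_0$ of $\tilde w$. By Cauchy--Schwarz, its contribution is at most $\tilde\sigma(I)$ times
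\[
\tilde w(\{x_0\})\int\frac{d\tilde\sigma(y)}{(y-x_0)^2}
=\lim_{\eta\downarrow0}\PP\tilde w(x_0+i\eta)\,\PP\tilde\sigma(x_0+i\eta)\le\tilde{\mathscr A}.
\]
The dual condition follows in the same way, using the adjoint of \eqref{e:close} and $J:=(\pi')^{-1}(I)$. Here $I\setminus J$ contains at most one atom of $\tilde\sigma$.
\end{proof}

For the rest of the paper, $(\sigma,w)$ is a discrete pair, so that all integrals against the weights are finite sums.

\section{The Interval to Kernel Reduction}\label{s:reduction}

We show that the hypotheses of Theorem~\ref{t:main} imply those of Theorem~\ref{t:kernel}. The basic identity is
\begin{equation}\label{e:resolvent}
\frac{k_z(y)}{y-x}=k_z(x)\Bigl(\frac1{y-x}-k_z(y)\Bigr).
\end{equation}

\begin{proposition}\label{p:reduction}
The inequalities \eqref{e:kernel} hold with $\mathscr K\lesssim\mathscr A^{1/2}+\mathscr T_0$.
\end{proposition}

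\begin{proof}
By symmetry we consider only the first inequality. Fix $z$, and put $\rho(t):=|t-z|$, so that $\|k_z\|_\sigma^2=\int\rho^{-2}d\sigma$. For $j\in\mathbb Z$ let
\[
U_j:=\{t\in\mathbb R: 2^j\le\rho(t)<2^{j+1}\},\qquad I_j:=\{t\in\mathbb R:\rho(t)<2^{j+2}\}.
\]
The sets $U_j$ partition the line, and each $I_j$ is an interval, possibly empty, containing $U_j$.

Let $x\in U_j$ be an atom of $w$. For $y\in I_j$ use \eqref{e:resolvent}, noting that $\rho(y)\le4\rho(x)$. For $y\notin I_j$ we have $\rho(y)\ge2\rho(x)$, and hence $|y-x|\ge\rho(y)/2$. Together these give
\begin{gather*}
|H(k_z\sigma)(x)|\le2^{-j}|H(\one_{I_j}\sigma)(x)|+4E(x),\\
\text{where}\quad E(x):=\int\frac{d\sigma(y)}{\rho(y)\max\{\rho(x),\rho(y)\}} .
\end{gather*}
Interval testing controls the first term:
\[
\sum_j4^{-j}\int_{U_j}|H(\one_{I_j}\sigma)|^2\,dw
\le\mathscr T_0^2\sum_j4^{-j}\sigma(I_j)\lesssim\mathscr T_0^2\int\frac{d\sigma}{\rho^2}.
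\]

The estimate for $E$ is a weighted Hardy inequality in the sense of \cite{M}, which we prove directly. For $\tau>0$ put $\rho_\tau:=\max\{\rho,\tau\}$. The point $\zeta=\re z+i\tau$ satisfies $|t-\zeta|^2\le2\rho_\tau(t)^2$, and so
\begin{equation}\label{e:tails}
\int\frac{d\sigma}{\rho_\tau^2}\int\frac{dw}{\rho_\tau^2}
\le\frac4{\tau^2}\,\PP\sigma(\zeta)\,\PP w(\zeta)\le\frac{4\mathscr A}{\tau^2}.
\end{equation}
Write $E(x)^2$ as a double integral in $y$ and $y'$. At the cost of a factor of two, restrict it to $\rho(y')\ge\rho(y)$. With
\[
R:=\rho(y),\qquad p:=\rho_R(x),\qquad q:=\rho(y'),\qquad m:=\min\{p,q\}\ge R,
\]
the integrand is $1/R$ times
\[
\frac1{pq\max\{p,q\}}=\frac{m}{p^2q^2}
=2\int_{m/2}^m\frac{d\tau}{p^2q^2}
\le2\int_{R/2}^\infty\frac{d\tau}{\rho_\tau(x)^2\rho_\tau(y')^2}.
\]
The last step holds because $\rho_\tau(x)\le p$ and $\rho_\tau(y')\le q$ for $\tau\le m$. By \eqref{e:tails}, the integral of the right side against $dw(x)\,d\sigma(y')$ is at most $16\mathscr A/R$. Integrating in $y$ gives $\|E\|_w^2\le32\mathscr A\int\rho^{-2}d\sigma$.
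\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Proposition~\ref{p:nec} gives $\mathscr H\lesssim\mathscr N$. Proposition~\ref{p:reduction} and Theorem~\ref{t:kernel} give $\mathscr N_0\lesssim\mathscr A^{1/2}+\mathscr T_0$ for every discrete pair. Lemma~\ref{l:discrete} then gives $\mathscr N\lesssim\mathscr H$.
\end{proof}

The two remaining sections prove Theorem~\ref{t:kernel}. They are independent of \S\ref{s:discrete} and \S\ref{s:reduction}, except for the notation $\PP$ and the identity \eqref{e:resolvent}.

\section{Averages, Variance, and the Laplacian}\label{s:laplace}

For a real, finitely supported measure $\nu$, define $\QQ\nu$ by
\[
\int k_z\,d\nu=\QQ\nu(z)+i\,\PP\nu(z).
\]
This function is holomorphic in $z=\xi+i\eta\in\mathbb C_+$, so $\QQ\nu$ and $\PP\nu$ are harmonic. Write $\{\varphi,\psi\}:=\varphi_\xi\psi_\eta-\varphi_\eta\psi_\xi$ for the Jacobian. The Cauchy--Riemann equations say that, for every smooth $\varphi$,
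\begin{equation}\label{e:CR}
\nabla\varphi\cdot\nabla\QQ\nu=\{\varphi,\PP\nu\}.
\end{equation}

Fix real functions $f\in L^2(\sigma)$ and $g\in L^2(w)$. Put $u:=\PP\sigma$ and $v:=\PP w$. These functions are positive on $\mathbb C_+$. The Poisson averages of $f$, $g$, $Hw$ and $H\sigma$ are
\[
a:=\frac{\PP(f\sigma)}u,\qquad b:=\frac{\PP(gw)}v,\qquad
r:=\frac{\PP\bigl((Hw)\,\sigma\bigr)}u,\qquad s:=\frac{\PP\bigl((H\sigma)\,w\bigr)}v .
\]
We also need the variances of $H\sigma$ and $Hw$,
\[
\Phi:=\PP\bigl((H\sigma)^2w\bigr)-s^2v,\qquad
\Psi:=\PP\bigl((Hw)^2\sigma\bigr)-r^2u .
\]
By Cauchy--Schwarz, $\Phi$ and $\Psi$ are non-negative.

The bilinear form, localized at $z$, is
\begin{equation}\label{e:Lambda}
\Lambda_{f,g}(z):=\im z\iint\frac{f(y)g(x)}{y-x}\,\re\bigl(k_z(y)\overline{k_z(x)}\bigr)\,d\sigma(y)\,dw(x).
\end{equation}
Multiply \eqref{e:resolvent} by $\overline{k_z(x)}\,\im z$, take real parts, and integrate. This gives
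\begin{equation}\label{e:Lambda2}
\Lambda_{f,g}=\PP\bigl(g\,H(f\sigma)\,w\bigr)-\QQ(f\sigma)\,\PP(gw).
\end{equation}
Let $\theta:=\Lambda_{1,1}$. Interchanging $\sigma$ and $w$ in \eqref{e:Lambda} changes the sign of $\theta$. Hence \eqref{e:Lambda2} gives two expressions for it:
\begin{equation}\label{e:theta}
\theta=v\,(s-\QQ\sigma)=u\,(\QQ w-r).
\end{equation}

The testing hypothesis is used only through the next lemma.

\begin{lemma}\label{l:variance}
If \eqref{e:kernel} holds with $\mathscr K=1$, then on $\mathbb C_+$,
\[
0\le\Phi\le u,\qquad 0\le\Psi\le v,\qquad \theta^2+u^2v^2\le uv .
\]
\end{lemma}

\begin{proof}
By \eqref{e:resolvent},
\[
H(k_z\sigma)(x)=k_z(x)\bigl(H\sigma(x)-\QQ\sigma(z)-iu(z)\bigr).
\]
With respect to the measure $\im z\,|k_z|^2\,dw$, which has mass $v(z)$, the function $H\sigma$ has mean $s(z)$. Therefore
\[
\im z\,\|H(k_z\sigma)\|_w^2=\Phi+v(s-\QQ\sigma)^2+vu^2=\Phi+\frac{\theta^2+u^2v^2}v .
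\]
By hypothesis this is at most $\im z\,\|k_z\|_\sigma^2=u$, which proves the first and third assertions. The second follows in the same way from the dual hypothesis.
\end{proof}

If $f$ and $g$ are constant, then $\Lambda_{f,g}=ab\theta$. The central computation concerns the error in this formula for general $f$ and $g$.

\begin{lemma}\label{l:laplace}
The function $D:=\Lambda_{f,g}-ab\theta$ satisfies
\begin{equation}\label{e:laplace}
\tfrac12\Delta D=uv\{a,b\}-\theta\,\nabla a\cdot\nabla b-av\,\nabla b\cdot\nabla s+bu\,\nabla a\cdot\nabla r .
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{e:Lambda2} the first term is harmonic, and the second is a product of two harmonic functions. So by \eqref{e:CR},
\begin{equation}\label{e:DLambda}
\begin{split}
\tfrac12\Delta\Lambda_{f,g}&=-\nabla(bv)\cdot\nabla\QQ(f\sigma)=\{au,bv\}\\
&=ab\{u,v\}+bu\{a,v\}+av\{u,b\}+uv\{a,b\}.
\end{split}
\end{equation}
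In particular, $\frac12\Delta\theta=\{u,v\}$. Since $u$, $au$, $v$ and $bv$ are harmonic,
\[
\tfrac12\Delta a=-\frac{\nabla a\cdot\nabla u}u,\qquad
\tfrac12\Delta b=-\frac{\nabla b\cdot\nabla v}v .
\]
The product rule now gives
\begin{align*}
\tfrac12\Delta(ab\theta)
&=ab\{u,v\}+\theta\,\nabla a\cdot\nabla b\\
&\qquad+b\,\nabla a\cdot\Bigl(\nabla\theta-\frac\theta u\nabla u\Bigr)
+a\,\nabla b\cdot\Bigl(\nabla\theta-\frac\theta v\nabla v\Bigr)\\
&=ab\{u,v\}+\theta\,\nabla a\cdot\nabla b
+bu\,\nabla a\cdot\nabla\frac\theta u+av\,\nabla b\cdot\nabla\frac\theta v .
\end{align*}
By \eqref{e:theta} and \eqref{e:CR},
\[
\nabla a\cdot\nabla\frac\theta u=\{a,v\}-\nabla a\cdot\nabla r,\qquad
\nabla b\cdot\nabla\frac\theta v=\{u,b\}+\nabla b\cdot\nabla s .
\]
Subtract from \eqref{e:DLambda}. The first three Jacobian terms cancel, and \eqref{e:laplace} remains.
\end{proof}

\begin{remark}
In the language of the dyadic proof, the first two terms of \eqref{e:laplace} are the diagonal terms, and the last two are the paraproducts. The stopping form and the terms handled by functional energy have no counterpart.
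\end{remark}

\section{The Kernel Testing Theorem}\label{s:core}

We now prove Theorem~\ref{t:kernel}. Replacing $w$ by $\mathscr K^{-2}w$ divides the norm of the operator, and both constants in \eqref{e:kernel}, by $\mathscr K$. So we assume that $\mathscr K=1$. The kernel is real, and by duality and homogeneity it suffices to show that, for real $f$ and $g$,
\begin{equation}\label{e:goal}
|\langle H(f\sigma),g\rangle_w|\le\tfrac52\bigl(\|f\|_\sigma^2+\|g\|_w^2\bigr).
\end{equation}

\subsection{The Superharmonic Majorant}
Define $M:=M_f+M_g$, where
\begin{align*}
M_f&:=\tfrac52\,\PP(f^2\sigma)-\tfrac32\,a^2u-\frac{(au)^2}{u+\Phi},\\
M_g&:=\tfrac52\,\PP(g^2w)-\tfrac32\,b^2v-\frac{(bv)^2}{v+\Psi}.
\end{align*}
By Cauchy--Schwarz, $a^2u\le\PP(f^2\sigma)$ and $b^2v\le\PP(g^2w)$. Since $\Phi,\Psi\ge0$, it follows that $M\ge0$.

\begin{lemma}\label{l:majorant}
On $\mathbb C_+$ we have $|\Delta D|\le-\Delta M$.
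\end{lemma}

\begin{proof}
Let $h$ be harmonic, let $\lambda$ be smooth and positive, and put $\varphi=h/\lambda$. Then
\begin{equation}\label{e:quotient}
\tfrac12\Delta\frac{h^2}\lambda=\lambda|\nabla\varphi|^2-\tfrac12\varphi^2\Delta\lambda .
\end{equation}
Indeed, $h^2/\lambda=\lambda\varphi^2$, and expanding shows that the two sides differ by $\varphi\Delta(\lambda\varphi)=0$. Put
\[
X:=\sqrt u\,|\nabla a|,\quad Y:=\sqrt v\,|\nabla b|,\quad
X':=|a|\sqrt v\,|\nabla s|,\quad Y':=|b|\sqrt u\,|\nabla r| .
\]
Applying \eqref{e:quotient} with $(h,\lambda)=(au,u)$ and $(h,\lambda)=(sv,v)$ gives
\[
\tfrac12\Delta(a^2u)=X^2,\qquad -\tfrac12\Delta\Phi=v|\nabla s|^2 .
\]
Apply it once more with $(h,\lambda)=(au,u+\Phi)$, and drop the gradient term. As $\Phi\le u$ by Lemma~\ref{l:variance},
\[
\tfrac12\Delta\frac{(au)^2}{u+\Phi}\ge\Bigl(\frac{au}{u+\Phi}\Bigr)^2v|\nabla s|^2\ge\tfrac14X'^2 .
\]
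The same computations apply to $M_g$, so
\begin{equation}\label{e:DM}
-\tfrac12\Delta M\ge\tfrac32(X^2+Y^2)+\tfrac14(X'^2+Y'^2).
\end{equation}

On the other hand, $\{a,b\}^2+(\nabla a\cdot\nabla b)^2=|\nabla a|^2|\nabla b|^2$. By Cauchy--Schwarz and Lemma~\ref{l:variance},
\[
\bigl|uv\{a,b\}-\theta\,\nabla a\cdot\nabla b\bigr|\le(u^2v^2+\theta^2)^{1/2}|\nabla a|\,|\nabla b|\le XY .
\]
Lemma~\ref{l:laplace} therefore gives
\begin{align*}
\tfrac12|\Delta D|&\le XY+X'Y+XY'\\
&\le\tfrac12(X^2+Y^2)+\bigl(\tfrac14X'^2+Y^2\bigr)+\bigl(X^2+\tfrac14Y'^2\bigr).
\end{align*}
The last expression is the right side of \eqref{e:DM}.
\end{proof}

\subsection{The Minimum Principle}
We use the following classical fact. If $G\in C^2(\mathbb C_+)$ satisfies $\Delta G\le0$, and $\liminf_{z\to\zeta}G(z)\ge0$ for every $\zeta\in\mathbb R\cup\{\infty\}$, then $G\ge0$.

\begin{lemma}\label{l:minimum}
On $\mathbb C_+$ we have $|D|\le M$.
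\end{lemma}

\begin{proof}
The supports of the weights are finite and disjoint, so $f(y)g(x)/(y-x)$ is bounded on their product. Cauchy--Schwarz in \eqref{e:Lambda} then shows that $|\Lambda_{f,g}|$ and $|\theta|$ are at most a constant times $\sqrt{uv}$. The averages $a$ and $b$ are bounded. Hence $|D|\le C\sqrt{uv}$, where $C$ may depend on $\sigma,w,f,g$ but not on $z$.

Fix $\kappa>0$ and a choice of sign, and let
\[
G:=M+\kappa(u+v)\pm D .
\]
By Lemma~\ref{l:majorant}, $\Delta G\le0$. Since $M\ge0$,
\[
G\ge\kappa(u+v)-C\sqrt{uv}\ge-\frac{C^2}{4\kappa}\min\{u,v\}.
\]
Every real point lies outside one of the two supports, so one of $u$ and $v$ tends to zero there. At infinity both do. The minimum principle gives $G\ge0$. Now let $\kappa\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:kernel}]
By Lemma~\ref{l:variance}, $|ab\theta|\le|ab|\sqrt{uv}\le\frac12(a^2u+b^2v)$. Together with Lemma~\ref{l:minimum} and the definition of $M$, this gives
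\[
|\Lambda_{f,g}|\le M+\tfrac12(a^2u+b^2v)\le\tfrac52\bigl(\PP(f^2\sigma)+\PP(g^2w)\bigr).
\]
Evaluate at $z=i\eta$, multiply by $\eta$, and let $\eta\to\infty$. For all real $x$ and $y$ we have $\eta^2k_{i\eta}(y)\overline{k_{i\eta}(x)}\to1$. Therefore
\begin{gather*}
\eta\,\Lambda_{f,g}(i\eta)\to\langle H(f\sigma),g\rangle_w,\\
\eta\,\PP(f^2\sigma)(i\eta)\to\|f\|_\sigma^2,\qquad
\eta\,\PP(g^2w)(i\eta)\to\|g\|_w^2 .
\end{gather*}
This proves \eqref{e:goal}, and with it Theorems~\ref{t:kernel} and~\ref{t:main}.
\end{proof}

\end{document}
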